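\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Detecting growth in subgroups of prime-power index]{Detecting the Growth of Free Group Automorphisms in Subgroups of Prime-Power Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be any automorphism of a finitely generated free group $F$, and let $p$ be any prime. We prove that $F$ has a characteristic subgroup $S$ of $p$-power index such that $\phi$ grows on $S^{\ab}$ as it does on $F$: either polynomially of the same degree, or exponentially. The proof uses relative train track maps, and needs neither cubulations nor Dehn filling theorems.
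\end{abstract}
\maketitle

Abelianising a free group can destroy all the dynamics of an automorphism. One may hope to recover them by passing first to a subgroup of finite index. Work of Piggott, Hadari, Liu and Hanany, recalled below, shows that some subgroup of finite index always suffices. We show that it can be taken from a standard series of subgroups with finite $p$-group quotients, for a prime $p$ prescribed in advance.

Let $F$ be a non-trivial finitely generated free group and let $\phi\in\Aut(F)$. The growth function $\cG_\phi(k)$ measures the length of the image of a basis under $\phi^k$, up to simultaneous conjugation. We write $\cG^{\ab}_\phi(k)$ for the norm of $\phi^k$ on $F^{\ab}$. The notation $u\simeq v$ means that $u$ and $v$ have the same polynomial degree $d\geq0$, or are both exponential (see \S\ref{s:growth}). For a prime $p$, put
\[
F^{(0)}=F,\qquad F^{(i+1)}=[F^{(i)},F^{(i)}]\,(F^{(i)})^p .
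\]
These subgroups are characteristic and have $p$-power index.

\begin{thm}[Main Theorem]\label{main}
Let $\phi\in\Aut(F)$ and let $p$ be a prime. For all sufficiently large $i$, the restriction $\theta$ of $\phi$ to $S=F^{(i)}$ satisfies
\[
\cG^{\ab}_\theta\simeq\cG_\phi .
\]
More precisely:
\begin{enumerate}
\item if $\phi$ grows polynomially of degree $d$, then the eigenvalues of $\theta^{\ab}$ are roots of unity and its largest Jordan block has size $d+1$;
\item otherwise $\theta^{\ab}$ has an eigenvalue of modulus greater than $1$.
\end{enumerate}
\end{thm}

We place this in context. The polynomial case was first treated by Piggott, who builds covers by completing graph immersions. That construction does not restrict the deck group.

\begin{thm}[Piggott \cite{Pig}; see Remark \ref{based}]
If $\phi$ grows polynomially, then $\cG^{\ab}_{\phi|_S}$ has the same degree as $\cG_\phi$ for some characteristic subgroup $S$ of finite index.
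\end{thm}

The exponential case goes back to a question of McMullen \cite{McM} about pseudo-Anosov maps, answered by Liu \cite{Liu} and by Hadari \cite{Had}. Hadari also treats fully irreducible automorphisms of $F$, and his covers have solvable deck group. Using their theorems and ideas from \cite{DHKT}, Hanany recently removed the irreducibility hypothesis.

\begin{thm}[Hanany {\cite[Theorem 1.4]{Han}}]
If $\phi$ grows exponentially, then it has an eigenvalue off the unit circle on the homology of some invariant subgroup of finite index.
\end{thm}

The Main Theorem strengthens both statements, and its proof uses neither. To our knowledge, the existence of a nilpotent cover as in (2) is new even for fully irreducible automorphisms and for pseudo-Anosov maps of surfaces with boundary.

Control of the deck group has the following consequences.

\begin{cor}\label{prop-p}
Suppose that $\phi,\phi'\in\Aut(F)$ induce conjugate outer automorphisms of the pro-$p$ completion of $F$, for one prime $p$. Then $\cG_\phi\simeq\cG_{\phi'}$.
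\end{cor}

\begin{cor}\label{closure}
Let $H\leq F$ be a finitely generated subgroup with $\phi(H)=H$, on which $\phi$ grows polynomially. Then $\phi$ grows polynomially on the closure of $H$ in the pro-$p$ topology of $F$.
\end{cor}

We also detect the degree of each polynomially growing conjugacy class, even when $\phi$ itself grows exponentially.

\begin{thm}\label{classes}
Let $\phi\in\Aut(F)$, let $p$ be a prime, and suppose that the conjugacy class of $w\in F$ grows polynomially under $\phi$. For all sufficiently large $i$, the class of $w^{[F:F^{(i)}]}$ in $H_1(F^{(i)})$ grows with the same degree.
\end{thm}

\begin{rem}[Limits of the Main Theorem]
The exponential rate itself cannot be matched. If a pseudo-Anosov map has an odd-pronged singularity away from the punctures, then its homological spectral radii on finite covers are bounded away from its stretch factor \cite{McM}.

Nor can the derived length of $F/S$ be bounded in terms of the rank. Let $F=\langle a,b,c\rangle$, and let $w\neq1$ lie in the $(l+1)$-st derived subgroup of $\langle a,b\rangle$. The automorphism fixing $a,b$ and sending $c$ to $cw$ grows linearly. It is trivial on $F/[S,S]$ whenever $F/S$ has derived length at most $l$.

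We have not been able to extend Theorem \ref{classes} to individual exponentially growing classes.
\end{rem}

In the polynomial case we keep Piggott's idea of lifting cancelling subpaths to different sheets, but carry it out in an invariant tree. A $p$-cover cannot always separate the subpaths. We show that those it fails to separate have equal leading terms, and so reinforce one another.

In the exponential case we argue by contradiction. If all eigenvalues in $p$-covers are roots of unity, then the mapping torus virtually maps onto a non-abelian free group. In deep covers of this free group, the polytope of homology directions has many vertices, all with large denominators. Each vertex accounts for a number of eigenvalues proportional to its denominator, and there are not enough eigenvalues.

The transition graph, its polytope and vertex subgraphs, and the use of nilpotent quotients to prevent cancellation are from Hadari \cite{Had}. Liu \cite{Liu} plays homology directions against the factorisation of polynomials of Mahler measure one. The passage from Alexander modules to free quotients is due to Howie \cite{How}; see also Button \cite{But}. Our collapse of lower strata is an elementary form of the fillings used in \cite{DHKT,Han}.

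The paper is organised as follows. In \S\ref{s:growth} we fix notation, and in \S\ref{s:poly} we prove the polynomial case. In \S\ref{s:trans} we translate the exponential case into a statement about a labelled graph. Three algebraic lemmas are proved in \S\ref{s:alg} and applied in \S\ref{s:exp}. The consequences above are derived in \S\ref{s:cons}.

\section{The growth of an automorphism}\label{s:growth}

Fix a prime $p$ and a basis of $F$. Write $|w|$ for word length and $\|w\|$ for cyclically reduced length.

\begin{defn}
Put $\cG_\phi(k)=\min_{c\in F}\max_a|c\,\phi^k(a)\,c^{-1}|$, where $a$ ranges over the basis. A function $u$ has \emph{degree} $d$ if $1+u(k)$ lies between two positive multiples of $k^d$ for $k\geq1$. It is \emph{exponential} if $c^k\leq u(k)\leq C^k$ for some $c,C>1$ and all large $k$. We say that $\phi$ \emph{grows polynomially} if $\cG_\phi$ is bounded by a polynomial.
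\end{defn}

We shall use the standard inequalities
\begin{equation}\label{helly}
\|\phi^k(w)\|\leq|w|\,\cG_\phi(k),\qquad \cG_\phi(k)\leq\max_{|w|\leq2}\|\phi^k(w)\| .
\end{equation}
The first is clear. For the second, let $\ell$ be the right-hand side. The subtrees of the Cayley tree on which the elements $\phi^k(a)$ have displacement at most $\ell$ meet pairwise. Indeed, if $x$ and $y$ have disjoint axes at distance $D$, then $\|xy\|=\|x\|+\|y\|+2D$. So these subtrees have a common vertex.

Let $K$ be a normal subgroup of finite index. View $H_1(K)$ as the group of $1$-cycles in the Cayley graph of $F/K$, with the $\ell^1$ norm $|\cdot|_1$. Conjugation by $F$ preserves this norm, and $|[y]|_1\leq\|y\|$ for $y\in K$. If $K$ is $\phi$-invariant, it follows that
\begin{equation}\label{upper}
\cG^{\ab}_{\phi|_K}=O(\cG_\phi),
\end{equation}
and that, for characteristic $K$, the spectral radius on $H_1(K)$ depends only on the outer class of $\phi$.

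\begin{rem}\label{based}
Piggott's growth function omits the minimum over $c$, and his equivalence identifies bounded and linear functions. The minimum is needed. Let $\psi(a)=a$, $\psi(b)=ba$, and let $\phi(w)=b\psi(w)b^{-1}$. Then $|\phi^k(a)|$ is quadratic, while by \eqref{upper} the growth on every $H_1(K)$ is at most linear. His theorem should therefore be read for conjugacy classes, which is how its proof proceeds.
\end{rem}

Call a subgroup of $F$ \emph{$p$-open} if it contains some $F^{(i)}$. Every normal subgroup of $p$-power index is $p$-open, and a $p$-open subgroup of a $p$-open subgroup is $p$-open. A subgroup $H$ is \emph{closed} if $H=\bigcap_iHF^{(i)}$.

\begin{lem}\label{series}
\begin{enumerate}
\item The trivial subgroup, centralisers and free factors are closed.
\item If $H$ is a free factor of $F$, then $H\cap F^{(i)}=H^{(i)}$, and $H_1(H^{(i)})$ injects into $H_1(F^{(i)})$.
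\item If $K'\leq K$ has finite index, then $H_1(K';\Q)\to H_1(K;\Q)$ is onto.
\end{enumerate}
\end{lem}

\begin{proof}
Free groups are residually finite $p$-groups, so the trivial subgroup and centralisers are closed. A free factor $H$ is the fixed set of a retraction $F\to H$, which maps $F^{(i)}$ onto $H^{(i)}$. This gives the rest of (1), and (2). For (3), every element of $K$ has a power in $K'$.
\end{proof}

By (3), eigenvalues and lower bounds on growth persist when we pass to deeper invariant subgroups. Throughout, we put
\[
G=F\rtimes\langle t\rangle,\qquad twt^{-1}=\phi(w).
\]

\section{The Main Theorem in the polynomial case}\label{s:poly}

In this section $\phi$ grows polynomially. Let $\cK$ be the set of normal subgroups of $G$ that are $p$-open subgroups of $F$. ``For small $K$'' means for all $K\in\cK$ inside some $F^{(i)}$.

\subsection{Pairs of stable letters}

Let $K\in\cK$. Call a positive multiple $m$ of $[F:K]$ a \emph{period} of $K$ if the elements $g^m$, for $g\in Ft$, all have the same central image in $G/K$, and act unipotently on $H_1(K)$. Periods exist: $G/K$ is finite-by-cyclic, and by \eqref{upper} and Kronecker's theorem the eigenvalues of $t$ on $H_1(K)$ are roots of unity. Multiples of periods are periods.

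Write $1+N$ for the action of $t^m$ on $H_1(K)$. For $g,h\in Ft$ we have
\begin{equation}\label{binom}
[g^{mk}h^{-mk}]=\sum_{j<k}(1+N)^j[g^mh^{-m}]=\sum_{i\geq1}\binom ki N^{i-1}[g^mh^{-m}].
\end{equation}
So there is a unique polynomial $P_K(g,h)$, with coefficients in $H_1(K;\Q)$, whose value at each period $k$ is $[g^kh^{-k}]$. It vanishes at $0$, and
\[
P_K(g,h)+P_K(h,h')=P_K(g,h').
\]
Similarly, for $w\in F$ there is a polynomial $P_K(w)$ whose value at each period $k$ is $\frac1e[\phi^k(w^e)]$, where $w^e\in K$. Both polynomials are natural under inclusions $K'\leq K$. We give the zero polynomial degree $0$.

\begin{prop}\label{polyprop}
\begin{enumerate}
\item For $g,h\in Ft$ there is an integer $d=d(g,h)\geq0$ such that $|g^kh^{-k}|=O(k^d)$ and $\deg P_K(g,h)=d$ for small $K$.
\item For $w\in F$ there is an integer $d\geq0$ such that $\|\phi^k(w)\|=O(k^d)$ and $\deg P_K(w)=d$ for small $K$.
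\end{enumerate}
\end{prop}

The length bounds force degree at most $d$ for every $K$. By naturality, it is then enough to find one $K$ giving degree at least $d$. We induct on the rank of $F$, the case $F=1$ being trivial. We may replace $\phi$ by a positive power, since $|g^{k+1}h^{-k-1}|\leq C|g^kh^{-k}|+C$ and $\phi$ is Lipschitz.

\subsection{An invariant tree}

By \cite[Theorem 5.1.5]{BFH}, a power of $\phi$ is represented by a vertex-fixing map of a graph without valence-one vertices, of the form $e_i\mapsto e_iu_i$. Here the $e_i$ are the edges and $u_i$ is a closed path in $e_1\cup\dots\cup e_{i-1}$. In the universal cover, collapse every edge except the lifts of the last $e_i$. This gives a tree $T$ on which $G$ acts without inversions. The group $F$ acts freely and transitively on the edges, and its vertex stabilisers $F_v$ are free factors of smaller rank.

Each edge $\epsilon$ is fixed by a unique element $t_\epsilon\in Ft$. For $a\in F$ we have $t_{a\epsilon}=at_\epsilon a^{-1}$, whence
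\begin{equation}\label{conj}
t_\epsilon^k\,a\,t_\epsilon^{-k}=t_\epsilon^k\,t_{a\epsilon}^{-k}\,a .
\end{equation}

For $K\in\cK$, let $H_v$ be the image of $H_1(K\cap F_v;\Q)$ in $H_1(K;\Q)$. It depends only on the orbit $Kv$. Since edge stabilisers in $K$ are trivial, the $H_v$ for distinct orbits are independent. Their sum is the kernel of the map to $H_1(K\bs T;\Q)$.

If $g,h\in Ft$ both fix $v$, then $P_K(g,h)$ has coefficients in $H_v$. Conjugation by $h$ grows polynomially on $F_v$. So Proposition \ref{polyprop}(1) holds for this pair, by induction and Lemma \ref{series}(2).

Now let $x\in F\cup Ft$ be hyperbolic on $T$. List the edges of its axis $A$ in the direction of translation as $(\epsilon_j)_{j\in\Z}$. Let $v_j$ be the vertex between $\epsilon_j$ and $\epsilon_{j+1}$, and put $t_j=t_{\epsilon_j}$. The sequence $d(t_j,t_{j+1})$ is periodic. Let $d_x$ be its maximum.

If $m$ is a period of $K$, then $x^m$ acts trivially on $K\bs T$, because it lies either in $K$ or in $Kt_\epsilon^m$ for every edge $\epsilon$.

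\begin{lem}[The Axis Lemma]\label{axis}
Let $B$ be a finite set of vertices of $T$, possibly together with the vertices of the axis $A'$ of a hyperbolic element of $Ft$, where $A\cap A'$ is bounded. There are $K\in\cK$ and a vertex $v\in A$ with $Kv\cap B=\emptyset$ such that, for each period $m$ of $K$:
\begin{enumerate}
\item the segment of $A$ between the midpoints of $\epsilon_0$ and $x^m\epsilon_0$ projects to a cycle in $K\bs T$ with non-zero coefficient on some edge at the image of $v$;
\item if $d_x\geq1$, then the $H_v$-component of $P_K(t_0,t_{x^m\epsilon_0})$ has degree $d_x$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: leading terms.} Suppose that $d=d_x\geq1$. Choose $K_0\in\cK$ such that some $P_{K_0}(t_j,t_{j+1})$ has degree $d$. Take a period $m_0$ of $K_0$, with operator $N$, and put
\[
L_j=N^{d-1}[t_j^{m_0}t_{j+1}^{-m_0}]\in H_1(K_0;\Z).
\]
By \eqref{binom}, $NL_j=0$, and the coefficient of $k^d$ in $P_{K_0}(t_j,t_{j+1})$ is $L_j/(d!\,m_0^d)$. Conjugation by $x^{m_0}$ acts as $1$ or $1+N$, so the sequence $(L_j)$ is periodic. We can therefore choose $v=v_i\notin B$ with $L_i\neq0$. We can also choose $s$ such that distinct values of $L_j$ are distinct modulo $p^s$. Take $K_1\in\cK$ inside $[K_0,K_0]K_0^{p^s}$.

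If $d_x=0$, take any $v=v_i\notin B$ and any $K_1\in\cK$.

\emph{Step 2: a free quotient.} Let $\Sigma$ be the convex hull of $A\cup B$. Up to the action of $G$, it contains finitely many pairs of adjacent edges. At most one element of $F$ carries one edge of such a pair to the other. After shrinking $K_1$, the map $\Sigma\to K_1\bs T$ is therefore locally injective.

Let $U$ be the subgroup generated by the vertex stabilisers in $K_1$. It is normal in $G$. The tree $\bar T=U\bs T$ is the universal cover of $K_1\bs T$, with free deck group $\Phi=K_1/U$. The tree $\Sigma$ embeds in $\bar T$, and we denote images by bars.

A power of $x$ acts on $\bar T$ as a deck transformation with axis $\bar A$. Its centraliser $C$ in $\Phi$ is closed, and acts on $\bar A$ by translations with finitely many orbits. The same holds for $\bar A'$.

\emph{Step 3: separation.} Let $C'\leq\Phi$ be closed, and let $y$ be a vertex with $\bar v\notin C'y$. As $\Phi$ acts freely, $\Phi^{(l)}\bar v$ misses $C'y$ for large $l$. Apply this to the finitely many orbits, under closed subgroups, that make up $\bar A$ and $\bar B$. We obtain $l$ with
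\[
\Phi^{(l)}\bar v\cap\bar B=\emptyset,\qquad \Phi^{(l)}\bar v\cap\bar A\subseteq C\bar v .
\]
Let $K\in\cK$ be the preimage of $\Phi^{(l)}$ in $K_1$. Then $Kv\cap B=\emptyset$.

Call $j$ a \emph{visit} if $v_j\in Kv$. The segment in (1) contains at least one visit. At each visit, an element of $C$ carries the ordered pair $(\bar\epsilon_i,\bar\epsilon_{i+1})$ to $(\bar\epsilon_j,\bar\epsilon_{j+1})$. So in $K_1\bs T$, and hence in its cover $K\bs T$, all visits arrive along the same half-edge and leave along a different one. This proves (1).

At each visit we also have $\epsilon_j\in K_1\epsilon_i$ and $\epsilon_{j+1}\in K_1\epsilon_{i+1}$. Thus $t_j\equiv t_i$ and $t_{j+1}\equiv t_{i+1}$ modulo $K_1$. If $d_x\geq1$, this gives $L_j\equiv L_i$ modulo $p^s$, so $L_j=L_i$. The component in (2) is the sum of $P_K(t_j,t_{j+1})$ over the visits in the segment. Its coefficient of $k^d$ therefore maps to a positive multiple of $L_i$ in $H_1(K_0;\Q)$. This proves (2).
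\end{proof}

\subsection{The inductive step}

\begin{proof}[Proof of Proposition \ref{polyprop}(1)]
\emph{Case 1: $g$ and $h$ are elliptic.} Take a geodesic $y_0,\dots,y_l$ from a vertex fixed by $g$ to a vertex fixed by $h$. Let $g_0=g$ and $g_{l+1}=h$, and let $g_1,\dots,g_l\in Ft$ fix the successive edges. Then $g_j$ and $g_{j+1}$ both fix $y_j$. Put $d=\max_jd(g_j,g_{j+1})$. Since $g^kh^{-k}=\prod_jg_j^kg_{j+1}^{-k}$, its length is $O(k^d)$. Free factors are closed, so for small $K$ the $y_j$ lie in distinct $K$-orbits. The terms of $P_K(g,h)=\sum_jP_K(g_j,g_{j+1})$ then lie in independent subspaces, and the degree is $d$.

\emph{Case 2: $g$ and $h$ are hyperbolic and their axes share a ray.} The commutator $[g,h]\in F$ fixes a subray, so it is trivial. Thus $g^kh^{-k}=w^k$, where $w=gh^{-1}$. If $w=1$, take $d=0$. Otherwise take $d=1$ and $K=F^{(i)}$, where $w\in F^{(i)}\smallsetminus F^{(i+1)}$.

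\emph{Case 3: all other pairs.} If $g$ is elliptic, put $g^*=g$ and $D(g)=0$. If $g$ is hyperbolic, let $\epsilon$ be the edge $\epsilon_0$ of its axis, and put $g^*=t_\epsilon$ and $D(g)=d_g+1$. In the latter case, with $b=gt_\epsilon^{-1}$, equation \eqref{conj} gives
\[
g^kt_\epsilon^{-k}=\prod_{j<k}t_\epsilon^j\,b\,t_\epsilon^{-j}=\prod_{j<k}t_\epsilon^j\,t_{g\epsilon}^{-j}\,b .
\]
This has length $O(k^{D(g)})$. Define $h^*$ and $D(h)$ in the same way, and put
\[
d=\max\{D(g),\ d(g^*,h^*),\ D(h)\},
\]
where the middle term comes from Case 1. Then $|g^kh^{-k}|=O(k^d)$, and
\begin{equation}\label{three}
P_K(g,h)=P_K(g,g^*)+P_K(g^*,h^*)-P_K(h,h^*).
\end{equation}
If $d$ exceeds both $D(g)$ and $D(h)$, then this has degree $d$ for small $K$. Otherwise we may assume by symmetry that $g$ is hyperbolic and $d=d_g+1$.

Apply the Axis Lemma to $x=g$. Take for $B$ the vertices of the geodesic used for $(g^*,h^*)$ in Case 1, together with the axis of $h$ if it has one. Let $m$ be a period of the resulting $K$, and put $a=g^mt_\epsilon^{-m}\in K$. By \eqref{conj},
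\[
P_K(g,g^*)(k+m)-P_K(g,g^*)(k)=[a]+P_K(t_\epsilon,t_{g^m\epsilon})(k).
\]
The same formula holds for $h$ if it is hyperbolic. Take this difference in \eqref{three}, and discard constant terms. All remaining coefficients lie in $\bigoplus H_y$. Only the first term contributes to $H_v$, since $Kv\cap B=\emptyset$. If $d_g\geq1$, the Axis Lemma shows that the difference has degree at least $d_g$. Hence $\deg P_K(g,h)\geq d$.

If $d_g=0$, evaluate \eqref{three} at $m$ and map to $H_1(K\bs T;\Q)$. The first term gives the cycle in Lemma \ref{axis}(1), and the second vanishes. The third is zero or a cycle avoiding the image of $v$. So $P_K(g,h)\neq0$, and its degree is at least $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{polyprop}(2)]
The statement is unchanged if $t$ is replaced by another element of $Ft$. If $w$ fixes a vertex $v$, choose this element to fix $v$, and apply induction to $F_v$.

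If $w$ is hyperbolic, use $t_0$ and put $d=d_w$. By \eqref{conj}, $|t_0^kwt_0^{-k}|=O(k^d)$, and for a period $m$ of $K$,
\[
mP_K(w)=[w^m]+P_K(t_0,t_{w^m\epsilon_0}).
\]
For $d\geq1$ the Axis Lemma, with $B=\emptyset$, provides $K$ for which this has degree $d$. For $d=0$ there is nothing more to prove.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (1)]
Let $d$ be the largest of the integers given by Proposition \ref{polyprop}(2) for $|w|\leq2$. By \eqref{helly}, $\cG_\phi(k)=O(k^d)$. For $S=F^{(i)}$ with $i$ large, $\cG_\theta^{\ab}(k)\geq ck^d$ along the multiples of a period, for some $c>0$. As $\theta^{\ab}$ is invertible, such a bound holds for all $k$. By \eqref{upper}, both functions have degree $d$. Kronecker's theorem and the Jordan form give the rest.
\end{proof}

\section{Translating the exponential case}\label{s:trans}

\begin{defn}
An automorphism $\phi$ is \emph{$p$-neutral} if it has no eigenvalue of modulus greater than $1$ on any $H_1(F^{(i)};\C)$.
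\end{defn}

This is a property of the outer class, and it is unaffected by taking positive powers. By Lemma \ref{series}, it passes to invariant $p$-open subgroups and to invariant free factors. It passes to invariant free quotients $\bar F$, since $F^{(i)}$ maps onto $\bar F^{(i)}$. We must show that a $p$-neutral automorphism grows polynomially.

\subsection{Reduction to a train track map}

Let $f$ be a graph map taking vertices to vertices and edges to non-trivial edge paths. The \emph{Whitehead graph} at a vertex has as nodes the oriented edges starting there. Nodes $a$ and $b$ are joined if $\bar ab$ or $\bar ba$ is a subpath of some $f^k(e)$.

\begin{lem}[The Train Track Lemma]\label{tt}
Suppose that some $p$-neutral automorphism does not grow polynomially. Then there is a homotopy equivalence $f$ of a finite connected graph $Y$, of rank at least $2$, such that:
\begin{enumerate}
\item every path $f^k(e)$ is tight, and every $f(e)$ crosses every edge;
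\item all Whitehead graphs are connected;
\item $f$ fixes a vertex, is $p$-neutral, and is unipotent on $H_1(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following facts from \cite[\S5]{BH}. The automorphism has a relative train track representative $f_0:\Gamma\to\Gamma$ with an exponentially growing stratum $H$. This is the set of edges of an invariant subgraph $\Gamma_r$ that lie outside an invariant subgraph $\Gamma_{r-1}$. For each edge $e$ of $H$:
\begin{itemize}
\item the path $f_0(e)$ begins and ends with edges of $H$;
\item the number of edges of $H$ in $f_0^k(e)$ tends to infinity;
\item none of these edges cancels when $f_0^k(e)$ is tightened.
\end{itemize}
We also use that an automorphism mapping a free factor into itself maps it onto itself.

\emph{Step 1: collapsing the lower strata.} Consider subpaths $\bar a\beta b$ of the untightened paths $f_0^k(e)$, where $a,b,e$ are edges of $H$ and $\beta$ is a possibly trivial path in $\Gamma_{r-1}$. Write $Da$ for the first edge of $f_0(a)$. Every such subpath arises from one of the finitely many with $k=1$ by iterating
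\[
(a,\beta,b)\mapsto(Da,f_0(\beta),Db).
\]
For each of these finitely many triples, take the least $j\geq0$ with $D^ja=D^jb$, if there is one. The loop $f_0^j(\beta)$ is then essential, since edges of $H$ do not cancel. Choose $i$ so that none of these loops represents an element of $F^{(i)}$. As $F^{(i)}$ is characteristic, neither does any of their iterates.

Lift $f_0$ to the cover corresponding to $F^{(i)}$. In the preimage of $\Gamma_r$, collapse each component of the preimage of $\Gamma_{r-1}$ to a point. We obtain a self-map $f$ of a graph $W$. A backtrack in $f^k(e)$ would come from a subpath $\bar a\beta a$ in which $\beta$ lifts to a loop. So all the paths $f^k(e)$ are tight, and their lengths tend to infinity.

\emph{Step 2: a minimal subgraph.} Let $Y_0\subseteq W$ be a union of edges, invariant under some power of $f$, with as few edges as possible. Every power of the corresponding transition matrix is irreducible. After passing to a further power, each edge of $Y_0$ therefore maps over all of $Y_0$. In particular, $Y_0$ is connected.

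The component of $W$ containing $Y_0$ is a quotient of an invariant connected subgraph of the cover. Its fundamental group is thus an invariant quotient of an invariant free factor of $F^{(i)}$. The induced endomorphism is onto, hence an automorphism, and it is $p$-neutral. The same then holds on the free factor $\pi_1Y_0$.

\emph{Step 3: splitting vertices.} Split each vertex of $Y_0$ into one vertex for each component of its Whitehead graph, and call the result $Y$. The first-edge map preserves adjacency in Whitehead graphs, so $f$ lifts to $Y$. Properties (1) and (2) hold, and $Y$ is connected by (1). As $\pi_1Y$ is a free factor of $\pi_1Y_0$, the lift is a $p$-neutral homotopy equivalence. By Kronecker's theorem, a power satisfies (3). Taking powers preserves (1) and (2), since a subpath of $f^k(e)$ occurs in $f^{k'}(e')$ for all $e'$ and all $k'>k$.

Every edge lies in the interior of a tight path $f^k(e)$, so $Y$ has no vertex of valence one. If $Y$ were a circle, some $f^k(e)$ would contain the whole loop. The iterates of that loop would be tight and of unbounded length, which is impossible for a homotopy equivalence. So the rank is at least $2$.
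\end{proof}

From now until the end of \S\ref{s:exp}, we assume that $f:Y\to Y$ is as in Lemma \ref{tt}, and seek a contradiction. Let $F=\pi_1Y$, let $\phi$ be induced by $f$, and let $G$ be as before.

\subsection{The transition graph}

Let $X$ be the universal cover of $Y$. Let $\tilde f$ be the lift with $\tilde f(wx)=\phi(w)\tilde f(x)$, and let $e_1,\dots,e_n$ be oriented lifts of the edges of $Y$.

Define a directed graph $\cT$ with vertex set $G\times\{1,\dots,n\}$. Whenever $\tilde f(e_i)$ crosses $we_j$, draw an arrow
\[
(x,i)\longrightarrow(xt^{-1}w,j)
\]
for each $x\in G$. Give it the sign $\pm1$ according to the direction of crossing. The group $G$ acts freely on the left. Think of $(t^{-k}w,i)$ as the edge $we_i$ at level $k$. The arrows then lead from an edge at level $k$ to the edges of its image at level $k+1$.

\begin{lem}\label{T}
The graph $\cT$ is connected, and there is at most one directed path from any vertex to any other. If $G'\leq G$ has finite index, then $G'\bs\cT$ is strongly connected.
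\end{lem}

\begin{proof}
Two edges of $X$ that are adjacent in a Whitehead graph lie in a common path $\tilde f^k(\epsilon)$. At any level they are therefore connected through $\epsilon$, taken $k$ levels lower. Since the Whitehead graphs and $X$ are connected, each level lies in one component. Arrows join consecutive levels, so $\cT$ is connected.

A tight path in a tree crosses each edge at most once, which gives the second claim. Each arrow of $G\bs\cT$ lies on a closed directed path, so the same holds in every finite cover. A connected graph with this property is strongly connected.
\end{proof}

For $G'$ of finite index, choose a lift of each vertex of $\cT'=G'\bs\cT$. Each arrow of $\cT'$ acquires a label in $G'$, and the label of a path is the product of the labels of its arrows. Summing signed labels gives a square matrix $A'$ over $\Z G'$, indexed by the vertices of $\cT'$. Write $A$ for this matrix when $G'=G$ and the lifts are the $(1,i)$.

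\begin{lem}\label{adm}
Suppose that $F\cap G'$ is $p$-open in $F$. Let $\rho$ be a complex representation of $G'$ with finite image, such that $\rho(F\cap G')$ is a $p$-group. Then $\rho(A')$ has spectral radius at most $1$.
\end{lem}

\begin{proof}
The matrix $\rho(A')$ is conjugate to $(\mathrm{Ind}_{G'}^G\rho)(A)$, and the induced representation kills some $K=F^{(i)}$. So we may take $G'=G$.

Choose $m$ such that $\rho(t^m)=1$ and $\phi^m$ is trivial on $F/K$. Then $A^m=t^{-m}B$, where $\tilde f^m(e_i)=\sum_jB_{ij}e_j$ as chains, and $\rho(A)^m=\rho(B)$. The map $\tilde f^m$ acts on $C_1(K\bs X;\C)=\C[F/K]^n$ by the matrix $B$. So each eigenvalue of $\rho(B)$ occurs on this space. It therefore occurs on $H_1(K;\C)$ or on $C_0(K\bs X;\C)$. Both have spectral radius at most $1$, the first by $p$-neutrality and the second because vertices map to vertices.
\end{proof}

\section{Three algebraic lemmas}\label{s:alg}

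\begin{lem}[The Cyclotomic Lemma]\label{cyc}
Let $B(x)$ be a square matrix over $\Z[x_1^{\pm1},\dots,x_b^{\pm1}]$. Suppose that its spectral radius is at most $1$ whenever all the $x_i$ are roots of unity of $p$-power order. Then
\[
\det(I-zB(x))=\prod_i(1-\zeta_ix^{a_i}z^{k_i}),
\]
where the $\zeta_i$ are roots of unity, $a_i\in\Z^b$ and $k_i\geq1$.
\end{lem}

\begin{proof}
By continuity, the bound holds on the whole unit torus. By Jensen's formula, the determinant has Mahler measure $1$. Boyd's theorem \cite{Boyd} says that an integer polynomial of measure $1$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials. Split these into binomials, normalised so that $k_i\geq0$. The determinant equals $1$ at $z=0$, so no $k_i$ is zero and there is no extra monomial factor.
\end{proof}

Let $Q$ be a finitely generated torsion-free nilpotent group. Its group ring $\Z Q$ is an Ore domain. The rank of a matrix over $\Z Q$ means its rank over the division ring of fractions.

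\begin{lem}[The Rank Lemma]\label{rank}
Let $M_1,\dots,M_l$ be matrices over $\Z Q$, of ranks $r_1,\dots,r_l$. There is a representation $\sigma:Q\to\mathrm{GL}_s(\Z)$, with $s\geq1$ and image a finite $p$-group, such that $\sigma(M_j)$ has rank $r_js$ for each $j$.
\end{lem}

\begin{proof}
By the Ore condition, each $M_j$ can be put in echelon form using row swaps and operations $R\mapsto aR-bR'$ with $a\neq0$. Let $y\neq0$ be the product of all the multipliers $a$ and all the pivots. It suffices to make $\sigma(y)$ invertible over $\Q$. We may work over a cyclotomic field, and afterwards restrict scalars and choose an invariant lattice.

Take a central series $Q=Q_0>\dots>Q_c=1$ with infinite cyclic factors. We show by downward induction on $i$ that each non-zero $y\in\Z Q_i$ is invertible in some representation of $Q$ with finite $p$-group image. For $i=c$ the trivial representation works.

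Let $g$ generate $Q_i$ modulo $Q_{i+1}$. After multiplying by a power of $g$, write $y=\sum_{j\geq0}y_jg^j$ with $y_j\in\Z Q_{i+1}$ and $y_0\neq0$. Choose $\sigma$ with $\sigma(y_0)$ invertible. The polynomial $\det\sum_j\sigma(y_jg^j)z^j$ is non-zero at $z=0$. Hence it is non-zero at some root of unity $\zeta$ of $p$-power order.

The torsion-free nilpotent group $Q/Q_{i+1}$ is residually a finite $p$-group \cite{Gru}. So it has a finite $p$-quotient in which the order of $g$ is divisible by that of $\zeta$. As $g$ is central there, its $\zeta$-eigenspace in the regular representation is a non-zero representation $\tau$. Then
\[
(\sigma\otimes\tau)(y)=\Bigl(\sum_j\sigma(y_jg^j)\zeta^j\Bigr)\otimes I
\]
is invertible.
\end{proof}

\begin{lem}[The Largeness Lemma]\label{large}
There are a subgroup $G_1\leq G$ of finite index, with $F\cap G_1$ $p$-open in $F$, and an epimorphism $\omega$ from $G_1$ to a non-abelian free group $\Phi$.
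\end{lem}

\begin{proof}
As $\phi$ is unipotent on $F^{\ab}$, there is a $\phi$-invariant epimorphism $\psi:F\to\Z$. Choose $w$ with $\psi(w)=1$. Then $M=H_1(\ker\psi)$ is a module over $\Lambda=\Z[x^{\pm1}]$, with $x$ acting as conjugation by $w$. It is free of rank $\operatorname{rank}F-1\geq1$, and $\phi$ acts on it by an invertible matrix $B(x)$.

The module $M/(x^{p^j}-1)M$ embeds equivariantly in $H_1(\psi^{-1}(p^j\Z))$. By $p$-neutrality, Lemma \ref{cyc} applies to $B$. Hence some power $B^m$ has an eigenvalue $x^b$, with $b\in\Z$.

Put $t'=w^{-b}t^m$ and $G_0=F\rtimes\langle t'\rangle$, and extend $\psi$ to $G_0$ by $\psi(t')=0$. The first homology of the kernel of this extension contains $M/(x^{-b}B^m-1)M$. It is therefore not a torsion $\Lambda$-module.

The rest is Howie's argument \cite{How}. Let $Z$ be a finite presentation complex for $G_0$. Let $\hat Z$ be its infinite cyclic cover determined by $\psi$, with vertex set $\Z$. There is a $\Lambda$-linear map $C_1(\hat Z)\to\Lambda$ that vanishes on boundaries but not on all cycles. One of its coefficients is a finitely supported integral $1$-cocycle $c$ that is non-zero on some loop $\gamma$.

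Let $c'$ be the coboundary of the indicator function of $\{k\geq k_0\}$. Choose $k_0$ so large that no edge or $2$-cell meets the supports of both $c$ and $c'$. For large $j$, the finite subcomplex formed by $\gamma$, the two supports and the $2$-cells meeting them embeds in $Z_j=\hat Z/p^j\Z$. So $c$ and $c'$ push forward to cocycles on $Z_j$, and no $2$-cell meets both supports.

Label each edge $e$ of $Z_j$ by $\alpha^{c(e)}\beta^{c'(e)}$ in the free group on $\alpha,\beta$. Each $2$-cell has trivial boundary label, so we obtain a homomorphism $\omega$ on $G_1=\pi_1Z_j=\psi^{-1}(p^j\Z)$. The class of $c'$ is $\psi/p^j\neq0$, and it vanishes on $\gamma$, whereas $c$ does not. So the image $\Phi$ of $\omega$ is not cyclic.
\end{proof}

\section{The Main Theorem in the exponential case}\label{s:exp}

Take $\omega:G_1\to\Phi$ from Lemma \ref{large}, and fix a basis of $\Phi$. Let $n_1$ be the number of vertices of $G_1\bs\cT$. Let $C$ bound the lengths of the $\omega$-images of the labels of its arrows.

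Choose $l$ so large that every non-trivial element of $\Phi'=\Phi^{(l)}$ has length greater than $Cn_1$. Put
\[
q=[\Phi:\Phi'],\qquad G'=\omega^{-1}(\Phi'),\qquad \cT'=G'\bs\cT .
\]
Then $F\cap G'$ is $p$-open, and $\cT'$ has $n'=n_1q$ vertices.

\subsection{The polytope of directions}

Let $\eta:G'\to H_1(\Phi')\cong\Z^b$ be induced by $\omega$. Here $b>q$, by Schreier's formula. For a closed directed path $c$ in $\cT'$, write $|c|$ for its length and $\eta(c)$ for the image of its label. This label is conjugate in $G_1$ to the label of the projection of $c$ to $G_1\bs\cT$. Hence
\begin{equation}\label{speed}
|\eta(c)|_1\leq C|c| .
\end{equation}

Let $\Pi$ be the convex hull of the points $\eta(c)/|c|$. It is a polytope, since the simple cycles suffice. By Lemma \ref{T}, $\pi_1\cT'$ maps onto $G'$, and directed cycles generate $H_1(\cT')$. So $\Pi$ spans $\mathbb R^b$ linearly. It therefore has more than $q$ non-zero vertices.

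For a vertex $v$ of $\Pi$, let $\cT_v$ be the union of the closed directed paths with $\eta(c)=|c|v$. \emph{Every} closed directed path in $\cT_v$ satisfies this equation. To see this, choose a linear functional $\xi$ whose minimum on $\Pi$ is attained only at $v$. The weight $\xi(\eta(c)-|c|v)$ is non-negative, and it vanishes exactly when the equation holds. Suppose that $c$ lies in a union of closed paths $c_i$ of weight zero. For large $L$, the cycle $L\sum c_i-c$ is a sum of directed cycles. Its weight is non-negative, so $c$ has weight zero.

Each component of $\cT_v$ is strongly connected. Pick one, and let $d_v$ be the greatest common divisor of the lengths of its closed directed paths.

\begin{lem}\label{den}
If $v\neq0$, then $d_v>n_1$.
\end{lem}

\begin{proof}
The vector $d_vv$ is an integral combination of classes $\eta(c)$. So it is a non-zero integral cycle in the Cayley graph of $\Phi/\Phi'$. Its support contains a circuit, which gives $|d_vv|_1>Cn_1$. By \eqref{speed}, $|v|_1\leq C$.
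\end{proof}

\subsection{Counting eigenvalues}

Let $A_v$ be obtained from $A'$ by keeping only the arrows of $\cT_v$.

\begin{lem}\label{stable}
There is a representation $\sigma:G\to\mathrm{GL}_s(\Z)$, with image a finite $p$-group, such that for every vertex $v$ the matrix $\sigma(A_v)$ has at least $d_vs$ non-zero eigenvalues, counted with multiplicity.
\end{lem}

\begin{proof}
Let $\gamma_j(F)$ be the lower central series of $F$. Its factors are free abelian, and they are quotients of tensor powers of $F^{\ab}$. So $\phi$ is unipotent on them, and $Q=G/\gamma_j(F)$ is torsion-free nilpotent.

By Lemma \ref{T}, distinct directed paths in $\cT'$ with the same length and end-points have distinct labels. Choose $j$ so that this remains true in $Q$ for paths of length $n'$. Then no cancellation occurs in the entries of $A_v^{n'}$ over $\Z Q$.

The vertices of the chosen component of $\cT_v$ fall into $d_v$ classes, which the arrows permute cyclically. Take one row of $A_v^{n'}$ from each class. These rows are non-zero and have disjoint supports. So $A_v^{n'}$ has rank $r_v\geq d_v$. As $A_v$ is an $n'\times n'$ matrix over a division ring, $A_v^{n'+1}$ also has rank $r_v$.

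The Rank Lemma gives $\sigma$ such that $\sigma(A_v)^{n'}$ and $\sigma(A_v)^{n'+1}$ both have rank $r_vs$, for every $v$. All higher powers then have the same rank, so $\sigma(A_v)$ has exactly $r_vs$ non-zero eigenvalues.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (2)]
Let $B(x)$ be the image of $A'$ under $g\mapsto x^{\eta(g)}\sigma(g)$. It is a square matrix of size $n's$ over $\Z[x_1^{\pm1},\dots,x_b^{\pm1}]$. By Lemma \ref{adm}, it satisfies the hypothesis of the Cyclotomic Lemma. Thus
\[
\det(I-zB(x))=\prod_i(1-\zeta_ix^{a_i}z^{k_i}),\qquad\sum_ik_i\leq n's .
\]
The logarithm of the left-hand side is $-\sum_k\tr(B(x)^k)z^k/k$. Let $v$ be a vertex of $\Pi$. The coefficient of $x^{kv}$ in $\tr B(x)^k$ is a sum over the closed directed paths of length $k$ in $\cT_v$, and it equals $\tr\sigma(A_v)^k$. Keeping only the monomials $x^{kv}z^k$ in the logarithms of both sides, we obtain
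\[
\det(I-z\sigma(A_v))=\prod_{i\,:\,a_i=k_iv}(1-\zeta_iz^{k_i}).
\]
By Lemma \ref{stable}, this has degree at least $d_vs$. Distinct vertices use disjoint sets of indices $i$. Hence
\[
\sum_vd_v\leq n'=n_1q .
\]
But $\Pi$ has more than $q$ non-zero vertices, and each has $d_v>n_1$ by Lemma \ref{den}. This is a contradiction.

So no map as in Lemma \ref{tt} exists, and an automorphism that does not grow polynomially is not $p$-neutral. It has an eigenvalue of modulus greater than $1$ on some $H_1(F^{(i)})$, and hence on all later ones. By \eqref{upper}, both growth functions are exponential.
\end{proof}

\section{Proofs of the consequences}\label{s:cons}

\begin{proof}[Proof of Corollary \ref{prop-p}]
In the pro-$p$ completion, the closure $V$ of $F^{(i)}$ is characteristic and has abelianisation $H_1(F^{(i)};\Z_p)$. By hypothesis, a conjugate of $\phi$ differs from $\phi'$ by an inner automorphism. For suitably divisible $m$, their $m$-th powers differ by conjugation by an element of $V$. So $\phi^m$ and $\phi'^m$ have the same Jordan form on $H_1(F^{(i)})$. Take $i$ large and apply the Main Theorem.
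\end{proof}

\begin{proof}[Proof of Corollary \ref{closure}]
By Ribes and Zalesskii \cite{RZ}, the closure $\bar H$ is finitely generated and is a free factor of a $p$-open subgroup of $F$. By Lemma \ref{series}(2), each $\bar H^{(j)}$ therefore contains $\bar H\cap F^{(i)}$ for some $i$. So $H\bar H^{(j)}=\bar H$ for all $j$.

It follows that $H\cap\bar H^{(j)}$ maps onto $\bar H^{(j)}/\bar H^{(j+1)}=H_1(\bar H^{(j)};\Z/p)$. Its elements therefore span $H_1(\bar H^{(j)};\Q)$. Their classes grow at most polynomially, so $\phi|_{\bar H}$ is $p$-neutral. By the Main Theorem, it grows polynomially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}]
We may assume that $w\neq1$. By Levitt \cite[Proposition 1.4]{Lev}, $w$ lies in a finitely generated subgroup $H$ on which some representative of a positive power of the outer class of $\phi$ restricts to a polynomially growing automorphism. Replacing $\phi$ by this representative changes neither of the two degrees to be compared.

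By Corollary \ref{closure}, we may apply Proposition \ref{polyprop}(2) in $\bar H$. It gives $d$ and $j$ such that $\|\phi^k(w)\|=O(k^d)$, while the class of a power of $w$ in $H_1(\bar H^{(j)})$ grows with degree $d$. For large $i$, the subgroup $\bar H\cap F^{(i)}$ lies in $\bar H^{(j)}$, and by the Kurosh subgroup theorem it is a free factor of $F^{(i)}$. Its homology thus maps to $H_1(\bar H^{(j)})$ and injects into $H_1(F^{(i)})$. So the class of $w^{[F:F^{(i)}]}$ in $H_1(F^{(i)})$ grows at least like $k^d$. Since $|[y]|_1\leq\|y\|$, this class and the conjugacy class of $w$ both grow with degree exactly $d$.
\end{proof}

\end{document}
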